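\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\setenumerate{label={\rm(\alph*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\eps}{\varepsilon}
\newcommand{\dif}{\,\mathrm d}
\newcommand{\lebe}{\operatorname{L}}
\newcommand{\hold}{\operatorname{C}}
\newcommand{\bv}{\operatorname{BV}}
\newcommand{\bd}{\operatorname{BD}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\E}{\mathrm E}
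\newcommand{\Le}{\mathscr L}
\newcommand{\Ha}{\mathscr H}
\newcommand{\wstar}{\stackrel{*}{\rightharpoonup}}
\newcommand{\mres}{\mathbin{\vrule height 1.6ex depth 0pt width 0.13ex\vrule height 0.13ex depth 0pt width 1.3ex}}

\begin{document}

\title[Limiting Traces and the Flat Chain Conjecture]{On Limiting Traces of Jacobians and\\ the Flat Chain Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the flat chain conjecture of \textsc{Ambrosio} and \textsc{Kirchheim} for $k$-dimensional currents in $\R^n$ whenever $2\le k\le n-1$, that is, in all cases not covered by the theorems of \textsc{Schioppa} and of \textsc{De Philippis \& Rindler}. In terms of traces, we construct a measure on a compact, purely unrectifiable subset of $\R^3$ on which the fields $\nabla\pi_1\times\nabla\pi_2$ with Lipschitz potentials have a weakly* continuous normal trace, whereas general bounded solenoidal fields do not. The measure is explicit and arises from the Cantor part of a map of bounded deformation. The counterexamples can be made to satisfy the Morrey condition in every codimension $s>0$, or else to live on a set of dimension $k$, and both statements have a sharp form.
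\end{abstract}
\maketitle

\section{Introduction}

A trace theorem gives meaning to a function on a Lebesgue null set, and does so compatibly with passage to the limit. Let $\A[D]$ be a homogeneous, constant coefficient operator of order $m$ on $\R^n$, $n\ge2$, and let $0\le s<1$. \textsc{Gmeineder, Rai\c{t}\u{a} \& Van Schaftingen} \cite{GRV} proved that the limiting inequality
\begin{align}\label{eq:GRV}
\|D^{m-1}u\|_{\lebe^{\frac{n-s}{n-1}}(\mathrm d\mu)}\le c\,\|\mu\|_{\lebe^{1,n-s}}^{\frac{n-1}{n-s}}\|\A[D]u\|_{\lebe^1},
\qquad \|\mu\|_{\lebe^{1,\lambda}}:=\sup_{x,r}\frac{\mu(B(x,r))}{r^\lambda},
\end{align}
holds for all test maps $u$ and all positive measures $\mu$ precisely if $\A[D]$ is elliptic and cancelling. For the gradient, \eqref{eq:GRV} follows from the coarea formula, which decomposes the derivative of a $\bv$-function into rectifiable hypersurfaces. A recurring difficulty in \cite{GRV} is that no such decomposition is at hand for other operators, the symmetric gradient $\E u=\frac12(Du+Du^\top)$ being the first example.

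Here we turn this difficulty to account. We construct a map of bounded deformation whose strain charges a set that is negligible for all hypersurfaces, and we show that this part of the strain still supports a trace operator for Jacobians. This decides a conjecture of \textsc{Ambrosio \& Kirchheim} \cite{AK}.

\subsection{Limiting traces of top order}
Inequality \eqref{eq:GRV} concerns derivatives of order $m-1$. At top order and at the dual endpoint $p=\infty$, one asks instead whether a component of $\A[D]u\in\lebe^\infty$ can be restricted to $\mu$. The model case is the normal trace of a solenoidal field on a vector measure $\nu\mu$ in $\R^3$. It is stable if, for smooth $f$ and $A_l$,
\begin{align}\label{eq:flattrace}
\int f\,\curl A_l\cdot\nu\dif\mu\to0\qquad\text{whenever }A_l\to0\text{ uniformly and }\sup_l\|\curl A_l\|_\infty<\infty.
\end{align}
For compactly supported measures, this says that $\nu\mu$ is a \emph{flat chain} in the sense of \textsc{Whitney} and \textsc{Federer} \cite{Federer}. By the coarea formula, the singular part of $\nu\mu$ must then be made of rectifiable surfaces, cf.~Lemma~\ref{lem:flat}.

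Among the solenoidal fields are the products $\nabla\pi_1\times\nabla\pi_2$ with $\pi_1,\pi_2$ Lipschitz. Asking for a stable trace of these fields only, one arrives at the \emph{metric currents} of \cite{AK}; see Section~\ref{sec:currents} for the definitions. This requirement is formally weaker, since in the spirit of \textsc{Ornstein}'s Non-inequality \cite{Ornstein} a bounded solenoidal field need not have a Lipschitz potential.

Every compactly supported metric $k$-current $T$ in $\R^n$ induces a classical current $\widetilde T$ of finite mass, and every flat chain of finite mass arises in this way. The \emph{flat chain conjecture} \cite[Sec.~11]{AK} states that, conversely, $\widetilde T$ is always a flat chain. It is immediate for $k=0$. It was proved for $k=1$ by \textsc{Schioppa} \cite{Schioppa}, see also \textsc{Marchese \& Merlo} \cite{MM}, and for $k=n$ by \textsc{De Philippis \& Rindler} \cite{DR} as a consequence of their structure theorem for measures satisfying a linear PDE. \textsc{Tak\'a\v{c}} \cite{Takac} disproved a variant due to \textsc{Lang} \cite{Lang}, in which the mass is allowed to be infinite. To our knowledge, the original conjecture has remained open for all $2\le k\le n-1$. Our first main result completes the picture:

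\begin{theorem}\label{thm:FCC}
Let $n\ge1$ and $0\le k\le n$.  Then the following are equivalent:
\begin{enumerate}
\item\label{it:fcc_a} For every compactly supported metric $k$-current $T$ in $\R^n$, $\widetilde T$ is a flat chain.
\item\label{it:fcc_b} $k\in\{0,1,n\}$.
\end{enumerate}
\end{theorem}

Only \ref{it:fcc_a}$\implies$\ref{it:fcc_b} is new. It is implied by the following stronger statement.

\begin{theorem}\label{thm:main}
Let $2\le k\le n-1$. There exists a compact, purely $k$-unrectifiable set $K\subset\R^n$ with the following properties:
\begin{enumerate}
\item $K$ contains the support of a metric $k$-current $T$ with $\widetilde T\neq0$.
\item $S\mres K=0$ for every flat $k$-chain $S$ of finite mass.
\end{enumerate}
\end{theorem}

In particular, $T$ is singular to every normal $k$-current, so normal currents are not dense in mass among metric currents. Moreover, the slicing theorem does not extend to metric currents of finite mass, see Remark~\ref{rem:slicing}. We next determine how thick or thin a counterexample can be.

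\begin{theorem}\label{thm:size}
Let $2\le k\le n-1$. Then the following hold:
\begin{enumerate}
\item\label{it:thick} Let $\omega\colon(0,\infty)\to[1,\infty)$ be non-increasing and unbounded. There is a compactly supported metric $k$-current $T$ such that $\widetilde T$ is not flat and $\|T\|(B(x,r))\le\omega(r)r^n$ for all balls.
\item\label{it:thin} Let $\mathfrak h$ be a gauge function with $\mathfrak h(r)=o(r^k)$ as $r\searrow0$. In Theorem~\ref{thm:main} one can achieve $\Ha^{\mathfrak h}(K)=0$.
\item\label{it:sharp} If $T$ is a compactly supported metric $k$-current such that $\|T\|$ is absolutely continuous, or is carried by a set of $\sigma$-finite $\Ha^k$-measure, then $\widetilde T$ is flat.
\end{enumerate}
\end{theorem}

Part \ref{it:sharp} is a routine consequence of known results. We include it because it shows that \ref{it:thick} and \ref{it:thin} are optimal.

\subsection{Traces and maps of bounded deformation}
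In codimension one, the results can be stated without currents, for a measure that is admissible in \eqref{eq:GRV} for every $0<s<1$. We write $a\odot b=\frac12(a\otimes b+b\otimes a)$.

\begin{theorem}\label{thm:trace}
Let $n\ge3$. There exist a compact set $K\subset\R^n$, a positive measure $\mu\ne0$ on $K$ with $\mu\in\lebe^{1,n-s}$ for all $0<s\le n$, and a continuous map $\nu\colon K\to\R^n\setminus\{0\}$ such that:
\begin{enumerate}
\item\label{it:tr_a} There is a function $\varpi$ with $\varpi(t)\to0$ as $t\searrow0$ such that, for all smooth $\pi_1,\dots,\pi_{n-1}$ with $|\nabla\pi_i|\le1$,
\[
\Big|\int\det(\nabla\pi_1,\dots,\nabla\pi_{n-1},\nu)\dif\mu\Big|\le\varpi(\|\pi_1\|_\infty).
\]
\item\label{it:tr_b} There are smooth solenoidal fields $B_l\wstar0$ in $\lebe^\infty(\R^n,\R^n)$ with $\liminf_l\int B_l\cdot\nu\dif\mu>0$.
\item\label{it:tr_c} There is $u\in\bd(\R^n)$ with $\E u\mres K=(e_1\odot\nu)\mu$, whereas $|Dw|(K)=0$ for all $w\in\bv(\R^n)$.
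\end{enumerate}
\end{theorem}

The example is explicit. For $n=3$ it is obtained by restricting to a compact set the measure $\nu\mu$, where
\[
\nu=e_3-p_\infty(x_1)e_2,\qquad p_j(t)=\sum_{i\le j}\eps_i(-1)^{\lfloor t/r_i\rfloor},\qquad
\mu=\prod_{j\ge1}g\Big(\frac{x_3-p_j(x_1)x_2}{s_j}\Big)\Le^3.
\]
Here $g$ is a periodic probability density with gaps, and $r_1\gg s_1\gg r_2\gg s_2\gg\cdots$. Thus we alternately tilt a stack of sheets by $\pm\eps_j$ and split it into thinner sheets. Roughly speaking, a surface that tries to stay inside the stack loses a fraction of order $\eps_j$ of its area at step $j$. The trace of a Jacobian changes only by $\eps_j\beta_j$, where $\beta_j$ is the size of the $j$-th martingale increment of $\partial_1\pi$, and $\sum\beta_j^2$ is bounded. Any small positive sequence $(\eps_j)\in\ell^2\setminus\ell^1$ therefore gives a counterexample.

Several ingredients have precedents. An unpublished example attributed to \textsc{M\'ath\'e} provides a measure in $\R^3$ that has two independent decompositions into curves, in the sense of \cite{AM}, but none into surfaces. The gap between $\ell^2$ and $\ell^1$ drives \textsc{Schioppa}'s construction \cite{Schioppa2} of unrectifiable normal currents in higher codimension; these currents are flat, being normal. The use of laminates against $\lebe^1$-estimates is due to \textsc{Conti, Faraco \& Maggi} \cite{CFM}. The bound on $\sum\beta_j^2$ is a weighted martingale form of \textsc{Dorronsoro}'s theorem \cite{Dorronsoro}, and the test functions in Lemma~\ref{lem:curves} are modelled on the width functions of \textsc{Alberti, Cs\"ornyei \& Preiss} \cite{ACP}. The main new point is Proposition~\ref{prop:key}, which gives joint continuity of the Jacobian on such a measure.

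\subsection{Structure of the paper}
Section~\ref{sec:prelims} recalls the necessary facts on currents, and Section~\ref{sec:construction} defines the measures. The trace inequality for Jacobians is proved in Section~\ref{sec:l2}. Section~\ref{sec:l1} establishes unrectifiability and concludes the proofs of Theorems~\ref{thm:FCC} and~\ref{thm:main}. Theorems~\ref{thm:size} and~\ref{thm:trace} are proved in Sections~\ref{sec:size} and~\ref{sec:BD}, respectively.

\section{Preliminaries}\label{sec:prelims}

\subsection{General notation}
We denote by $\Le^n$ and $\Ha^k$ the Lebesgue and Hausdorff measures, and by $\Ha^{\mathfrak h}$ the Hausdorff measure with gauge $\mathfrak h$. For a bounded Lipschitz function we put $\|f\|_{\Lip}=\max\{\|f\|_\infty,\Lip(f)\}$. The space $\bd(\R^n)$ consists of the maps $u\in\lebe^1(\R^n,\R^n)$ for which $\E u$ is a finite measure. Unless stated otherwise, $c>0$ depends only on the dimensions and may change from line to line.

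\subsection{Currents and Jacobians}\label{sec:currents}
Following \cite{AK}, a \emph{metric $k$-current} in $\R^n$ is a multilinear functional $T(f,\pi)=T(f,\pi_1,\dots,\pi_k)$, where $f$ is bounded and Lipschitz and the $\pi_i$ are Lipschitz, such that:
\begin{enumerate}[label={\rm(M\arabic*)}]
\item\label{M1} $T(f,\pi^l)\to T(f,\pi)$ if $\pi^l\to\pi$ pointwise with bounded Lipschitz constants.
\item\label{M2} $T(f,\pi)=0$ if some $\pi_i$ is constant on a neighbourhood of $\{f\ne0\}$.
\item\label{M3} $|T(f,\pi)|\le\prod_i\Lip(\pi_i)\int|f|\dif\lambda$ for some finite measure $\lambda$.
\end{enumerate}
The least such $\lambda$ is denoted $\|T\|$. If it has compact support, the classical current $\widetilde T$ is defined by $\widetilde T(f\,\mathrm dx_{i_1}\wedge\dots\wedge\mathrm dx_{i_k})=T(f,x_{i_1},\dots,x_{i_k})$.

A compactly supported classical current $S$ is \emph{normal} if $S$ and $\partial S$ have finite mass. It is a \emph{flat chain} if it is a limit of normal currents, supported in a common compact set, in the norm
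\[
\mathbf F(S)=\sup\{S(\psi)\colon\|\psi\|_\infty\le1,\ \|\mathrm d\psi\|_\infty\le1\}.
\]
We use the following known facts.
\begin{enumerate}[label={\rm(P\arabic*)}]
\item\label{P1} A metric current extends to bounded Borel functions $f$ by means of \ref{M3}. Its restrictions to Borel sets and its push-forwards under Lipschitz maps are metric currents. If $T$ has compact support, then $T(f,\pi)=\widetilde T(f\,\mathrm d\pi_1\wedge\dots\wedge\mathrm d\pi_k)$ for smooth $\pi$, so $\widetilde T$ determines $T$. See \cite[Secs.~2, 3 and 11]{AK}.
\item\label{P2} The flat chains of finite mass are the limits in mass of normal currents supported in a common compact set. They are stable under restriction to Borel sets and under linear push-forwards. A flat chain supported in a linear subspace equals its push-forward under the orthogonal projection onto that subspace. See \cite[4.1.14--4.1.17]{Federer}.
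\item\label{P3} If $T$ is a metric $k$-current in $\R^k$, then $\|T\|\ll\Le^k$. See \cite[Thm.~1.15]{DR}.
\end{enumerate}
In $\R^{k+1}$ we identify a $k$-current of finite mass with a vector measure $v$, by letting $v$ act on $f\,\mathrm d\pi_1\wedge\dots\wedge\mathrm d\pi_k$ as $\int f\det(\nabla\pi_1,\dots,\nabla\pi_k,\mathrm dv)$. The current is normal if and only if all $\partial_av_b-\partial_bv_a$ are measures. Closed $k$-forms correspond to solenoidal fields.

We shall repeatedly integrate Jacobians by parts in the following form.

\begin{lemma}\label{lem:parts}
Let $U=\R^m$ or $U=(a,b)\times\R^{m-1}$, and let $\phi$ be a compactly supported Lipschitz function on $\overline U$.
\begin{enumerate}
\item\label{it:parts_a} If $v_1,\dots,v_m$ are Lipschitz on $\overline U$ and $\Lip(v_i)\le1$ for $i\ge2$, then
\[
\Big|\int_U\phi\det(\nabla v_1,\dots,\nabla v_m)\dif x\Big|\le\int_U|v_1||\nabla\phi|\dif x+\int_{\partial U}|v_1||\phi|\dif\Ha^{m-1}.
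\]
\item\label{it:parts_b} If $u,v\colon\overline U\to\R^m$ have $2$-Lipschitz components and $u=v$ on $\partial U$, then
\[
\Big|\int_U\phi\,(\det Du-\det Dv)\dif x\Big|\le c\,\|u-v\|_\infty\int_U|\nabla\phi|\dif x.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
After extending and mollifying, we may assume that $v_2,\dots,v_m$ are smooth. The determinant then equals $\nabla v_1\cdot X$ with $\operatorname{div}X=0$ and $|X|\le1$, so \ref{it:parts_a} follows from the divergence theorem. For \ref{it:parts_b}, exchange one component at a time and apply \ref{it:parts_a} with $v_1$ equal to the difference of the two exchanged components.
\end{proof}

The next lemma is the point at which the coarea formula enters. The argument is classical, cf.~\textsc{Hardt \& Pitts} \cite{HP}.

\begin{lemma}\label{lem:flat}
Let $k\ge1$, and let $K\subset\R^{k+1}$ be a compact set with $\Ha^k(K\cap\Sigma)=0$ for every $\hold^1$-hypersurface $\Sigma$. Then $|Dw|(K)=0$ for all $w\in\bv_{\rm loc}(\R^{k+1})$. Moreover, if $n\ge k+1$ and we regard $\R^{k+1}$ as a subspace of $\R^n$, then $S\mres K=0$ for every flat $k$-chain $S$ of finite mass in $\R^n$.
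\end{lemma}
\begin{proof}
The first claim follows from the coarea formula and the rectifiability of reduced boundaries \cite[Thms.~3.40 and 3.59]{AFP}. Also, $\Le^{k+1}(K)=0$ by Fubini's theorem.

Let $v$ be a normal $k$-current in $\R^{k+1}$, and let $\Gamma$ be the fundamental solution of the Laplacian. Then $w=\sum_a\partial_a\Gamma*v_a$ is locally integrable, and so is
\[
\partial_bw-v_b=\sum_a\partial_a\Gamma*(\partial_bv_a-\partial_av_b).
\]
Hence $w\in\bv_{\rm loc}$ and $|v|(K)=|Dw|(K)=0$. By \ref{P2}, all flat $k$-chains of finite mass in $\R^{k+1}$ vanish on $K$. Finally, for $S$ as in the statement, \ref{P2} shows that $S\mres K$ is such a chain.
\end{proof}

\section{Tilted Laminates}\label{sec:construction}

Fix $k\ge2$ and put $d=k+1$ and $Q=[0,1]^d$. We write $x=(x_1,x')\in\R\times\R^k$, and $\nabla'$ denotes the gradient in $x'$. Fix a non-negative $\varphi\in\hold_c^\infty((0,1)^k)$ with integral $1$, and numbers $\eps_j>0$ with
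\begin{align}\label{eq:l2}
\sum_{j\ge1}\eps_j^2\le\tfrac14.
\end{align}

We define scales $r_j,s_j$, slopes $p_j\colon\R\to\R$ and densities $\rho_j\colon\R^d\to[0,\infty)$ inductively, starting from
\[
r_0=s_0=1,\qquad p_0=0,\qquad\rho_0(x)=\mathbf 1_{[0,1)}(x_1)\varphi(x').
\]
The \emph{$j$-intervals} are the intervals $[lr_j,(l+1)r_j)\subset[0,1)$ with $l\in\Z$, and the \emph{$j$-slabs} are their products with $\R^k$. At every stage, $p_j$ is constant on each $j$-interval, and on each $j$-slab $\rho_j$ is a smooth function of $x'$ alone, supported in $Q$. Given the objects of index $j-1$, set
\[
M_{j-1}=r_{j-1}^{-1}\big(1+\sup\rho_{j-1}+\sup|\nabla'\rho_{j-1}|\big).
\]

\emph{Tilting.} Choose $r_j>0$ with
\begin{align}\label{eq:r}
r_{j-1}/r_j\in2\N,\qquad r_j\le s_{j-1},\qquad r_jM_{j-1}\le2^{-j}.
\end{align}
Put $h_j(t)=(-1)^{\lfloor t/r_j\rfloor}$ and $p_j=p_{j-1}+\eps_jh_j$. We also regard these as functions of $x$ through $x_1$, and define
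\[
\ell_j(x)=x_d-p_j(x_1)x_2,\qquad\nu_j(x)=e_d-p_j(x_1)e_2.
\]
Thus $\nabla\ell_j=\nu_j$ inside each $j$-slab.

\emph{Laminating.} Choose $s_j>0$ with
\begin{align}\label{eq:s}
s_jM_{j-1}\le2^{-j-4}r_j^{d+1}.
\end{align}
Then choose any $\alpha_j\in(0,\frac12]$ and any smooth, $1$-periodic function $g_j\ge0$ of mean $1$ that is supported in $\Z+[0,\alpha_j]$. Put
\[
\rho_j=\rho_{j-1}\,g_j(\ell_j/s_j).
\]

This completes the inductive step. Both $r_j$ and $\alpha_j$ may be taken as small as we please, a freedom that is used only in Section~\ref{sec:size}. We note that $s_j\le2^{-j-4}r_j\le2^{-j-4}s_{j-1}$.

Let $G_j=\int_0^{\ell_j}(g_j(t/s_j)-1)\dif t$. Then $|G_j|\le s_j$, and inside each $j$-slab we have
\begin{align}
\rho_j-\rho_{j-1}&=\rho_{j-1}\,\partial_dG_j,\label{eq:incr0}\\
\rho_j\nu_j-\rho_{j-1}\nu_{j-1}&=\rho_{j-1}\nabla G_j-\eps_jh_j\rho_{j-1}e_2.\label{eq:incr}
\end{align}
Integrating \eqref{eq:incr0} by parts in $x_d$ gives, for all $t\in[0,1)$ and all bounded Lipschitz functions $\phi$ on $\R^k$,
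\begin{align}\label{eq:weak}
\Big|\int\phi(x')\,(\rho_j-\rho_{j-1})(t,x')\dif x'\Big|\le s_jM_{j-1}\|\phi\|_{\Lip}.
\end{align}
By \eqref{eq:s}, it follows that
\begin{align}\label{eq:mass}
\tfrac12\le\int\rho_j(t,x')\dif x'\le2\qquad\text{for all }j\ge0,\ t\in[0,1),
\end{align}
and that $\rho_j(t,\cdot)\Le^k$ converges weakly* to a measure $\mu_t$ for every $t\in[0,1)$.

By \eqref{eq:r}, $(p_j)$ is a martingale on $[0,1)$ whose increments have modulus $\eps_j$. By \eqref{eq:l2}, it converges almost everywhere and in $\lebe^2$ to a function $p$. We set
\[
\mu_\infty=\int_0^1\delta_t\otimes\mu_t\dif t,\qquad\nu(x)=e_d-p(x_1)e_2.
\]
Since $\int|\nu_j-\nu|\rho_j\dif x\le2\|p_j-p\|_{\lebe^1(0,1)}\to0$, dominated convergence in $t$ yields
\begin{align}\label{eq:conv}
\rho_j\Le^d\wstar\mu_\infty,\qquad\rho_j\nu_j\Le^d\wstar\nu\mu_\infty,\qquad\rho_j|\nu_j|\Le^d\wstar|\nu|\mu_\infty.
\end{align}

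It remains to define the set $K$. Kolmogorov's maximal inequality and \eqref{eq:l2} show that $\sup_j|p_j|>1$ only on a subset of $[0,1)$ of measure at most $\frac14$. Also, $\sum_{j\ge1}4s_j/r_j\le\frac14$. By Egorov's theorem, there is therefore a compact set $C\subset(0,1)$ with $\Le^1(C)\ge\frac14$ on which $p_j\to p$ uniformly, and such that
\begin{align}\label{eq:C}
|p_j(t)|\le1,\qquad\dist(t,r_j\Z)\ge2s_j\qquad\text{for all }t\in C,\ j\ge1.
\end{align}
In particular, all $p_j$ and $p$ are continuous on $C$. Hence the set
\begin{align}\label{eq:K}
K=\big\{x\in Q\colon x_1\in C\text{ and }\ell_j(x)/s_j\in\Z+[0,\alpha_j]\text{ for all }j\ge1\big\}
\end{align}
is compact. For $t\in C$, the measure $\delta_t\otimes\mu_t$ is carried by $K$. We define
\begin{align}\label{eq:mu}
\mu=\mu_\infty\mres K=\int_C\delta_t\otimes\mu_t\dif t,
\end{align}
and note that $\mu(K)\ge\frac18$ by \eqref{eq:mass}.

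\section{Square Summable Tilts: The Trace Inequality for Jacobians}\label{sec:l2}

For a bounded Lipschitz function $f$ and a Lipschitz map $\pi=(\pi_1,\dots,\pi_k)$ on $\R^d$, put
\[
T_j(f,\pi)=\int f\rho_j\det(\nabla\pi_1,\dots,\nabla\pi_k,\nu_j)\dif x.
\]
The core of the paper is the following estimate, which is uniform in the Lipschitz map $\pi$.

\begin{proposition}\label{prop:key}
For all $0\le I<J$ we have
\[
|T_J(f,\pi)-T_I(f,\pi)|\le c\,\Big(2^{-I}+\Big(\sum_{j>I}\eps_j^2\Big)^{1/2}\Big)\|f\|_{\Lip}\prod_{i=1}^k\Lip(\pi_i).
\]
\end{proposition}
\begin{proof}
By homogeneity and mollification, we may assume that $\pi$ is smooth, that $\Lip(\pi_i)\le1$, and that $\|f\|_{\Lip}\le1$. Write $x=(x_1,x_2,y)$ with $y\in\R^{k-1}$. By \eqref{eq:incr},
\begin{align}\label{eq:split}
T_j(f,\pi)-T_{j-1}(f,\pi)=\mathbf I_j\pm\eps_j\mathbf{II}_j,
\end{align}
where
\begin{align*}
\mathbf I_j&=\sum_{j\text{-slabs }U}\int_Uf\rho_{j-1}\det(\nabla\pi_1,\dots,\nabla\pi_k,\nabla G_j)\dif x,\\
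\mathbf{II}_j&=\int f\rho_{j-1}h_j\det(\partial_1\pi,D_y\pi)\dif x.
\end{align*}
Inside each $(j-1)$-slab, both $|f\rho_{j-1}|$ and $|\nabla(f\rho_{j-1})|$ are bounded by $M_{j-1}$.

\emph{Step 1. The lamination term.} Apply Lemma~\ref{lem:parts}\ref{it:parts_a} with $v_1=G_j$ on each of the $1/r_j$ slabs. By \eqref{eq:s},
\begin{align}\label{eq:step1}
|\mathbf I_j|\le s_j\big(M_{j-1}+2M_{j-1}/r_j\big)\le c\,2^{-j}.
\end{align}

\emph{Step 2. A martingale.} Let $\pi^j$ be the map that agrees with $\pi$ on the hyperplanes $\{x_1\in r_j\Z\}$ and is affine in $x_1$ in between. Its components satisfy
\[
|\partial_1\pi^j_i|\le1,\qquad|\nabla'\pi^j_i|\le1,\qquad|\pi^j_i-\pi_i|\le r_j.
\]
Put $q_j=\partial_1\pi^j$. On the slab $[a,a+r_j)\times\R^k$, we have $q_j(x)=(\pi(a+r_j,x')-\pi(a,x'))/r_j$. Thus $q_j$ is independent of $x_1$ there, and $|\nabla'q_j|\le c/r_j$. We claim that
\begin{align}\label{eq:carleson}
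\sum_{j\ge1}\beta_j^2\le c,\qquad\text{where }\beta_j^2=\int\rho_{j-1}|q_j-q_{j-1}|^2\dif x.
\end{align}
Fix $x'$. On each $(j-1)$-interval, $\rho_{j-1}(\cdot,x')$ and $q_{j-1}(\cdot,x')$ are constant, and $q_{j-1}(\cdot,x')$ is the average of $q_j(\cdot,x')$. Hence
\[
\beta_j^2=\int\rho_{j-1}|q_j|^2\dif x-\int\rho_{j-1}|q_{j-1}|^2\dif x.
\]
Next we apply \eqref{eq:weak} to $\phi=|q_j(t,\cdot)|^2$ and integrate in $t$. This gives
\[
\Big|\int(\rho_j-\rho_{j-1})|q_j|^2\dif x\Big|\le c\,s_jM_{j-1}/r_j\le c\,2^{-j}.
\]
With $a_j=\int\rho_j|q_j|^2\dif x$, we thus have $\beta_j^2\le a_j-a_{j-1}+c\,2^{-j}$. Since $0\le a_j\le2k$ by \eqref{eq:mass}, summation proves \eqref{eq:carleson}.

\emph{Step 3. The tilt term.} We show that
\begin{align}\label{eq:step3}
|\mathbf{II}_j|\le c\,(\beta_j+2^{-j}).
\end{align}
We first replace $\pi$ by $\pi^j$. On each $j$-slab $h_j$ is constant, and $\pi=\pi^j$ on its boundary. For fixed $x_2$, we may therefore apply Lemma~\ref{lem:parts}\ref{it:parts_b} in the variables $(x_1,y)$. Integrating in $x_2$ and summing over the slabs, we find
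\[
\Big|\mathbf{II}_j-\int f\rho_{j-1}h_j\det(q_j,D_y\pi^j)\dif x\Big|\le c\,r_jM_{j-1}\le c\,2^{-j}.
\]
Next we replace $q_j$ by $q_{j-1}$. By the Cauchy--Schwarz inequality and \eqref{eq:mass},
\[
\Big|\int f\rho_{j-1}h_j\det(q_j-q_{j-1},D_y\pi^j)\dif x\Big|\le c\int\rho_{j-1}|q_j-q_{j-1}|\dif x\le c\,\beta_j.
\]
The remaining integral is small because $h_j$ oscillates. Let $\widehat\pi^j_i$ denote $\pi^j$ with its $i$-th component deleted, and let $\phi_i=f\rho_{j-1}(q_{j-1})_i$. Expanding the determinant along its first column gives
\[
\int f\rho_{j-1}h_j\det(q_{j-1},D_y\pi^j)\dif x=\sum_{i=1}^k(-1)^{i+1}\int_0^1h_j(t)F_i(t)\dif t,
\]
where
\[
F_i(t)=\int\phi_i(t,x')\det D_y\widehat\pi^j_i(t,x')\dif x'.
\]
Inside each $(j-1)$-slab we have $|\nabla\phi_i|\le cM_{j-1}$; this is the reason for the factor $r_{j-1}^{-1}$ in the definition of $M_{j-1}$. Let $t,t'$ lie in the same $(j-1)$-interval. Replacing $\phi_i(t,\cdot)$ by $\phi_i(t',\cdot)$ changes $F_i(t)$ by at most $cM_{j-1}|t-t'|$. The same bound holds if we then replace $\widehat\pi^j_i(t,\cdot)$ by $\widehat\pi^j_i(t',\cdot)$. Indeed, these maps differ by at most $c|t-t'|$, and Lemma~\ref{lem:parts}\ref{it:parts_b} applies in the variable $y\in\R^{k-1}$ for each fixed $x_2$. Therefore
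\[
|F_i(t)-F_i(t')|\le cM_{j-1}|t-t'|.
\]
Every $(j-1)$-interval is a union of pairs of adjacent $j$-intervals on which $h_j$ has opposite signs. Hence $|\int_0^1h_jF_i\dif t|\le cM_{j-1}r_j\le c\,2^{-j}$, and \eqref{eq:step3} follows.

\emph{Step 4. Conclusion.} By \eqref{eq:split}, \eqref{eq:step1} and \eqref{eq:step3},
\[
|T_J(f,\pi)-T_I(f,\pi)|\le c\sum_{j>I}(2^{-j}+\eps_j\beta_j).
\]
The claim now follows from the Cauchy--Schwarz inequality and \eqref{eq:carleson}.
\end{proof}

\begin{proposition}\label{prop:metric}
There is a metric $k$-current $T$ in $\R^d$, supported in $K$, with $\widetilde T=\nu\mu$ and $\|T\|\le\sqrt2\,\mu$.
\end{proposition}
\begin{proof}
By Proposition~\ref{prop:key}, the limit $T_\infty(f,\pi)=\lim_jT_j(f,\pi)$ exists. For fixed $f$, the convergence is uniform over maps $\pi$ with bounded Lipschitz constants. Each $T_j$ satisfies \ref{M1}, since its density is integrable and minors of gradients are weakly* continuous \cite[Thm.~2.16]{AFP}. Hence $T_\infty$ satisfies \ref{M1}.

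Multilinearity and \ref{M2} pass to the limit. By Hadamard's inequality and \eqref{eq:conv},
\[
|T_\infty(f,\pi)|\le\prod_i\Lip(\pi_i)\lim_{j\to\infty}\int|f||\nu_j|\rho_j\dif x=\prod_i\Lip(\pi_i)\int|f||\nu|\dif\mu_\infty,
\]
which is \ref{M3}. Also by \eqref{eq:conv}, $\widetilde T_\infty=\nu\mu_\infty$. By \ref{P1}, $T=T_\infty\mres K$ is a metric current. It has the stated properties because $|\nu|\le\sqrt2$ on $K$.
\end{proof}

\section{Non-summable Tilts: Proofs of Theorems~\ref{thm:FCC} and~\ref{thm:main}}\label{sec:l1}

From now on we assume, in addition to \eqref{eq:l2}, that
\begin{align}\label{eq:l1}
\sum_{j\ge1}\eps_j=\infty.
\end{align}
For instance, we may take $\eps_j=1/(3j)$.

\subsection{Curves and surfaces in $K$}
The laminations force curves in $K$ to be orthogonal to $\nu$. The tilts rule out all such curves along which $x_1$ is constant and $x_2$ varies.

\begin{lemma}\label{lem:curves}
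Let $\gamma\colon[0,1]\to\R^d$ be Lipschitz and let $A=\gamma^{-1}(K)$.
\begin{enumerate}
\item\label{it:cur_a} We have $\nu(\gamma)\cdot\dot\gamma=0$ almost everywhere on $A$.
\item\label{it:cur_b} If $\gamma_1$ is constant, then $\dot\gamma_2=0$ almost everywhere on $A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\theta\colon\R\to[0,1]$ be smooth and $1$-periodic, with mean $\frac34$ and with $\theta=1$ on a neighbourhood of $[0,\frac12]$. Put
\[
\theta_j=\theta(\ell_j/s_j),\qquad\Phi_j=\int_0^{\ell_j}\big(\theta(t/s_j)-\tfrac34\big)\dif t.
\]
Then $|\Phi_j|\le s_j$, and $\nabla\Phi_j=(\theta_j-\frac34)\nu_j$ wherever $x_1\notin r_j\Z$. By \eqref{eq:K}, $\theta_j=1$ in a neighbourhood of $K$.

\ref{it:cur_a} Let $\zeta_j(x)=\min\{1,\dist(x_1,r_j\Z)/s_j\}$ if $|p_j(x_1)|\le1$, and let $\zeta_j(x)=0$ otherwise. The functions $\zeta_j\Phi_j$ have uniformly bounded Lipschitz constants and tend to zero uniformly. Hence $\frac{\mathrm d}{\mathrm dt}\big((\zeta_j\Phi_j)\circ\gamma\big)\wstar0$ in $\lebe^\infty(0,1)$. By \eqref{eq:C}, $\zeta_j=1$ near $K$. So almost everywhere on $A$ this derivative equals $\frac14\nu_j(\gamma)\cdot\dot\gamma$, which converges uniformly on $A$ to $\frac14\nu(\gamma)\cdot\dot\gamma$. This proves \ref{it:cur_a}.

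\ref{it:cur_b} We may assume that the value of $\gamma_1$ lies in $C$, since otherwise $A$ is empty. Along $\gamma$, the $\nu_j$ are then constant vectors with $|\nu_j|\le\sqrt2$ and $\nu_j-\nu_{j-1}=\pm\eps_je_2$. In the rest of the proof, constants may depend on $\gamma$.

Put $\chi_0=1$ and $\chi_j=\prod_{i\le j}\theta_i(\gamma)$. These functions decrease to a limit $\chi$ that equals $1$ on $A$, and $\Lip(\chi_{j-1})\le c\sum_{i<j}s_i^{-1}\le c/s_{j-1}$. Fix an interval $I\subset[0,1]$ and set
\[
m_j=\int_I(\chi_{j-1}-\chi_j)\dif t,\qquad b_j=\int_I\chi_j\,\nu_j\cdot\dot\gamma\dif t.
\]
Then $m_j\ge0$ and $\sum_jm_j\le1$. An integration by parts gives
\[
\Big|b_j-\frac34\int_I\chi_{j-1}\,\nu_j\cdot\dot\gamma\dif t\Big|=\Big|\int_I\chi_{j-1}\frac{\mathrm d}{\mathrm dt}\Phi_j(\gamma)\dif t\Big|\le c\,\frac{s_j}{s_{j-1}}\le c\,2^{-j}.
\]
The integral on the left differs from $b_j$ by at most $c\,m_j$. Hence $|b_j|\le c(m_j+2^{-j})$, and so $\sum_j|b_j|<\infty$. On the other hand,
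\[
b_j-b_{j-1}=\pm\eps_j\int_I\chi_j\dot\gamma_2\dif t-\int_I(\chi_{j-1}-\chi_j)\,\nu_{j-1}\cdot\dot\gamma\dif t,
\]
and the last integral is bounded by $c\,m_j$. We conclude that
\[
\sum_{j\ge1}\eps_j\Big|\int_I\chi_j\dot\gamma_2\dif t\Big|<\infty.
\]
The integrals converge to $\int_I\chi\dot\gamma_2\dif t$, which must vanish by \eqref{eq:l1}. As $I$ was arbitrary, $\chi\dot\gamma_2=0$ almost everywhere.
\end{proof}

\begin{proposition}\label{prop:unrect}
We have $\Ha^k(K\cap\Sigma)=0$ for every $\hold^1$-hypersurface $\Sigma\subset\R^d$.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:curves}\ref{it:cur_a} to the coordinate curves of local parametrisations of $\Sigma$. By Fubini's theorem, $\nu(x)$ is normal to $\Sigma$ at $\Ha^k$-almost every $x\in K\cap\Sigma$. Since $\nu\cdot e_d=1$, near each such point $\Sigma$ is a Lipschitz graph $x_d=\psi(x_1,\dots,x_k)$, and countably many of these graphs cover all such points.

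On each graph, consider the curves $x_2\mapsto(x_1,\dots,x_k,\psi(x_1,\dots,x_k))$. They have constant first component and $\dot\gamma_2=1$. By Lemma~\ref{lem:curves}\ref{it:cur_b}, they meet $K$ in null sets. Another application of Fubini's theorem finishes the proof.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorems~\ref{thm:FCC} and~\ref{thm:main}]
Let $2\le k\le n-1$, and regard $\R^d$ as a subspace of $\R^n$. Let $K$ be as in \eqref{eq:K}, and let $T$ be the current from Proposition~\ref{prop:metric}, pushed forward by the inclusion. Then $\widetilde T\ne0$, since $\mu\ne0$ and $\nu\cdot e_d=1$. By Proposition~\ref{prop:unrect}, $K$ is purely $k$-unrectifiable. By Lemma~\ref{lem:flat}, every flat $k$-chain of finite mass vanishes on $K$. This proves Theorem~\ref{thm:main}.

As $\widetilde T=\widetilde T\mres K\neq0$ has finite mass, it is not flat. This gives \ref{it:fcc_a}$\implies$\ref{it:fcc_b} in Theorem~\ref{thm:FCC}. For the converse, every compactly supported finite measure is a flat $0$-chain, and the cases $k=1$ and $k=n$ are contained in \cite{Schioppa} and \cite{DR}.
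\end{proof}

\begin{remark}[Slicing]\label{rem:slicing}
Let $k=2$ and $n=3$. By \eqref{eq:mu}, we have for smooth $\pi$ that
\[
T(f,x_1,\pi)=\int_C\int f\,(\partial_2\pi+p(t)\partial_3\pi)\dif\mu_t\dif t.
\]
Thus the slices of $T$ by $x_1$ are the planar $1$-currents $(e_2+p(t)e_3)\mu_t$ with $t\in C$. None of them is induced by a metric current. Otherwise it would be flat by \cite{Schioppa}. However, it is non-zero and carried by a section of $K$, which is purely $1$-unrectifiable by Lemma~\ref{lem:curves}. This contradicts Lemma~\ref{lem:flat}.
\end{remark}

We do not obtain a characterisation of metric currents to replace the conjecture. Every metric current is tangent to the decomposability bundle $V(\lambda,\cdot)$ of its mass measure $\lambda$, see \cite{AM,ABM,Schioppa}. Our example removes the most natural further restriction, and leaves the following question.

\begin{problem}
Let $\lambda$ be a compactly supported finite measure on $\R^n$, and let $\tau\in\lebe^1(\lambda)$ be a $k$-vector field with $\tau(x)\in\bigwedge_kV(\lambda,x)$ almost everywhere. Is $\tau\lambda$ induced by a metric current?
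\end{problem}

\section{The Size of Counterexamples: Proof of Theorem~\ref{thm:size}}\label{sec:size}

\begin{proof}[Proof of \ref{it:thick}]
In the construction, take $\alpha_j=\frac12$ and $g_j\le3$, and choose $r_j$ so small that $\omega(r_j)\ge3^{j+1}$. Then $\rho_j\le3^j\|\varphi\|_\infty$. In this proof, constants may also depend on $\varphi$ and $r_1$.

Let $r_{j+1}\le r<r_j$ with $j\ge1$, and let $\phi$ satisfy $\mathbf 1_{B(x,r)}\le\phi\le\mathbf 1_{B(x,2r)}$ and $\|\phi\|_{\Lip}\le1/r$. By \eqref{eq:weak} and \eqref{eq:s},
\begin{align}\label{eq:morrey}
\mu(B(x,r))\le\int\phi\rho_{j+1}\dif x+\frac1r\sum_{i>j+1}2^{-i}r_i^{d+1}\le c\,3^{j+1}r^d\le c\,\omega(r)r^d.
\end{align}
For $r\ge r_1$, the final bound holds because $\mu(\R^d)\le2$. If $n=d$, a small multiple of $T$ therefore has the required properties. If $n>d$, define
\[
T'(f,\pi)=\int_{[0,1]^{n-d}}T\big(f(\cdot,z),\pi(\cdot,z)\big)\dif z.
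\]
By dominated convergence, $T'$ is a metric $k$-current in $\R^n$, and $\|T'\|\le\sqrt2\,\mu\otimes\Le^{n-d}$. So a small multiple of $T'$ satisfies the growth condition. The projection of $\widetilde{T'}$ onto $\R^d$ is $\widetilde T$, so $\widetilde{T'}$ is not flat by \ref{P2}.
\end{proof}

\begin{proof}[Proof of \ref{it:thin}]
By \eqref{eq:K}, the set $K$ lies within distance $\delta_j=\alpha_js_j$ of the set
\[
\{x\in[-1,2]^d\colon\ell_j(x)\in s_j\Z\}.
\]
The latter is contained in a finite number $N_j$ of hyperplanes, and $N_j$ is fixed before $\alpha_j$ is chosen. Hence $K$ can be covered by $cN_j\delta_j^{-k}$ sets of diameter at most $\delta_j$. Since $\mathfrak h(r)=o(r^k)$, we can choose $\alpha_j$ so small that $N_j\delta_j^{-k}\mathfrak h(\delta_j)\le1/j$. Then $\Ha^{\mathfrak h}(K)=0$.
\end{proof}

\begin{proof}[Proof of \ref{it:sharp}]
If $\|T\|\ll\Le^n$, then $\widetilde T$ is an integrable $k$-vector field. It is the limit in mass of its mollifications, and hence flat.

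For the second case, let $A$ be a compact, purely $k$-unrectifiable set with $\Ha^k(A)<\infty$; this includes the case $\Ha^k(A)=0$. By the Besicovitch--Federer theorem \cite[3.3.13]{Federer}, $\Le^k(P(A))=0$ for almost every orthogonal projection $P\colon\R^n\to\R^k$. For such $P$ and any Borel set $A'\subset A$, the push-forward $P_\#(T\mres A')$ vanishes by \ref{P1} and \ref{P3}. Hence $\widetilde T\mres A$ vanishes on all multiples of $\mathrm dP_1\wedge\dots\wedge\mathrm dP_k$. These covectors span $\bigwedge^k\R^n$, so $T\mres A=0$.

Now let $\|T\|$ be carried by a set of $\sigma$-finite $\Ha^k$-measure. By the above and inner regularity, $\|T\|$ is carried by the rectifiable part of this set and vanishes on $\Ha^k$-null sets. By \cite[Thm.~4.5]{AK}, such a current is a mass-convergent sum of Lipschitz images of currents in $\R^k$ with integrable densities. It is therefore flat.
\end{proof}

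\section{Implications for Traces and Bounded Deformation}\label{sec:BD}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Let $d=n$ and $k=n-1$, and carry out the construction as in the proof of Theorem~\ref{thm:size}\ref{it:thick} with $\omega(r)=1+\log^+(1/r)$. By \eqref{eq:morrey}, $\mu\in\lebe^{1,n-s}$ for all $0<s\le n$. The field $\nu$ is continuous on $K$ because $p$ is continuous on $C$.

\ref{it:tr_a} The integral in question is $T(1,\pi)$. If the claim were false, there would be maps $\pi^l$ with $1$-Lipschitz components such that $\|\pi^l_1\|_\infty\to0$ and $\inf_l|T(1,\pi^l)|>0$. After subtracting constants from $\pi_2^l,\dots,\pi_k^l$ and passing to a subsequence, $\pi^l$ converges locally uniformly to a map $\pi$ with $\pi_1=0$. This contradicts \ref{M1}.

\ref{it:tr_b} Let $\eta_\delta$ be an even mollifier supported in $B(0,\delta)$. The currents $\widetilde T*\eta_\delta$ are normal, and $\widetilde T$ is not flat. So there are $\kappa>0$ and, for all small $\delta$, smooth $k$-forms $\psi_\delta$ with
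\[
\|\psi_\delta\|_\infty\le1,\qquad\|\mathrm d\psi_\delta\|_\infty\le1,\qquad\widetilde T(\psi_\delta-\psi_\delta*\eta_\delta)\ge\kappa.
\]
By Cartan's formula, $\psi-\psi*\eta_\delta=\mathrm d(P_\delta\psi)+P_\delta\mathrm d\psi$, where
\[
P_\delta\psi(x)=\int\int_0^1\iota_z\psi(x-tz)\,\eta_\delta(z)\dif t\dif z,\qquad\|P_\delta\psi\|_\infty\le c\,\delta\|\psi\|_\infty.
\]
Thus the closed forms $\mathrm d(P_\delta\psi_\delta)$ are uniformly bounded, tend to zero in the sense of distributions, and satisfy $\widetilde T(\mathrm d(P_\delta\psi_\delta))\ge\kappa-c\,\delta$. The corresponding solenoidal fields, for $\delta=1/l$, are as required.

\ref{it:tr_c} The claim on $\bv$ follows from Proposition~\ref{prop:unrect} and Lemma~\ref{lem:flat}. Let $H_j(x)=\int_0^{x_1}h_j\dif t$, so that $|H_j|\le r_j$ and $H_j=0$ on $\{x_1\in r_{j-1}\Z\}$. Define
\[
u=\sum_{j\ge1}u_j,\qquad u_j=\rho_{j-1}\big(G_je_1-\eps_jH_je_2\big).
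\]
The series converges in $\lebe^1$ by \eqref{eq:mass}. The product rule gives
\begin{align*}
D(\rho_{j-1}G_j)&=\rho_{j-1}\nabla G_j\,\Le^n+\lambda_j,\\
D(\rho_{j-1}H_j)&=\rho_{j-1}h_je_1\,\Le^n+\lambda_j'.
\end{align*}
Here $\lambda_j'=H_j\nabla'\rho_{j-1}\Le^n$, and $\lambda_j$ consists of $G_j\nabla'\rho_{j-1}\Le^n$ and the jumps across $\{x_1\in r_j\Z\}$. By \eqref{eq:r} and \eqref{eq:s}, both measures have mass at most $c\,2^{-j}$. Both vanish on $K$, since $K$ is a Lebesgue null set that avoids these hyperplanes.

The symmetric gradient does not distinguish $e_2\otimes e_1$ from $e_1\otimes e_2$. Hence \eqref{eq:incr} yields
\[
\E u_j=e_1\odot(\rho_j\nu_j-\rho_{j-1}\nu_{j-1})\Le^n+e_1\odot\lambda_j-\eps_j\,e_2\odot\lambda_j'.
\]
The first terms telescope. By \eqref{eq:conv},
\[
\E u=(e_1\odot\nu)\mu_\infty-(e_1\odot e_n)\rho_0\Le^n+\sum_{j\ge1}\big(e_1\odot\lambda_j-\eps_j\,e_2\odot\lambda_j'\big).
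\]
This is a finite measure, and its restriction to $K$ is $(e_1\odot\nu)\mu$.
\end{proof}

\begin{remark}
The jump set of a $\bd$-map is rectifiable \cite{ACD}, and $K$ is a purely unrectifiable Lebesgue null set. Hence $\E u\mres K$ belongs to the Cantor part of $\E u$. Since $\nu\cdot e_1=0$, the counterexample is simply
\[
\widetilde T=2\,(\E u\mres K)\,e_1.
\]
For $\mathbb C$-elliptic operators such as $\E$, \textsc{Arroyo-Rabasa} \cite{AR} proved that $\A[D]u$ vanishes on $\Ha^{n-1}$-null sets and that, in the first order case, its tangent measures are built from plane waves. The proof of \ref{it:tr_c} applies to any admissible choice of the parameters. Combined with Theorem~\ref{thm:size}\ref{it:thin}, it shows that $\E u$ can nevertheless charge a purely $(n-1)$-unrectifiable set of dimension $n-1$.
\end{remark}

\end{document}
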